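\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The three-dimensional bases of fiberwise Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

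\begin{abstract}
We determine which Anosov flows on closed 3-manifolds are bases of fiberwise Anosov flows on torus bundles. They are the uniformly quasigeodesic flows which satisfy two conditions on the centralizers of periodic orbits.

In particular, an Anosov flow on a closed hyperbolic 3-manifold is a base if and only if it is not $\RR$-covered, and the Bonatti--Langevin flow is not a base.

\medskip\noindent\textbf{Keywords:} Anosov flow, fiberwise Anosov flow, quasigeodesic flow, lozenge, cube complex, Dehn filling.
\end{abstract}

\section{Introduction}

Anosov flows are plentiful in dimension three and scarce in higher dimensions. One can try to pass from the former to the latter by lifting a 3-dimensional Anosov flow to a torus bundle so that the lift is hyperbolic along the fibers. Such a lift is called a \emph{fiberwise Anosov flow}~\cite{FG,BBGH}, and we say that a flow is a \emph{base} if it has one (precise definitions are in Section~\ref{sec_obs}). Suspensions are bases, and Tomter~\cite{To} showed that certain geodesic flows are bases too. Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz proved the following dichotomy.

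\begin{theo}[\cite{BBGH}]\label{thm_old}
Let $\Phi^t$ be a fiberwise Anosov flow over an Anosov flow $\varphi^t$ on a closed 3-manifold. Either $\varphi^t$ and $\Phi^t$ are both suspensions, up to orbit equivalence, or the stable and unstable dimensions of $\Phi^t$ satisfy $s=u\ge3$.
\end{theo}

This theorem does not say which flows $\varphi^t$ occur in the second case. Paulet and Zhang~\cite{PZ} posed that question explicitly and gave the first obstruction: a base has only finitely many periodic orbits in each free homotopy class. They deduced that an $\RR$-covered base is algebraic.

In this article we answer the question completely. Let $G=\pi_1(M)$ act on the universal cover $\wt M$, and write $Z(g)$ for the centralizer of $g\in G$. A nontrivial element is \emph{periodic} if one of its nontrivial powers preserves an orbit of the lifted flow $\wt\varphi^t$. It is a \emph{free fiber} if it is not periodic and its centralizer contains a nonabelian free group. The model is the regular fiber of a free Seifert piece in the sense of~\cite{BF}. Two elements are \emph{commensurable} if they have a common nontrivial power.

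\begin{theo}\label{thm_main}
Let $\varphi^t$ be an Anosov flow on a closed 3-manifold $M$. Then $\varphi^t$ is the base of a fiberwise Anosov flow if and only if the following three conditions hold.
\begin{enumerate}
\item[\rm(C1)] The flow is uniformly quasigeodesic: there is $C>0$ such that $d(x,\wt\varphi^tx)\ge t/C-C$ for all $x\in\wt M$ and $t\ge0$.
\item[\rm(C2)] Any two commuting periodic elements are commensurable.
\item[\rm(C3)] For each periodic element $a$ there is a homomorphism $\chi\colon Z(a)\to\RR$, with $\chi(a)\ne0$, which vanishes on all free fibers contained in $Z(a)$.
\end{enumerate}
When they hold, the fiberwise Anosov flow can be chosen to be fiberwise affine.
\end{theo}

We assume neither transitivity nor orientability. Conditions (C2) and (C3) are automatic if $M$ is hyperbolic, and Fenley~\cite{Fe1,Fe3} has determined when (C1) holds in that case.

\begin{coro}\label{cor_hyp}
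An Anosov flow on a closed hyperbolic 3-manifold is a base if and only if it is not $\RR$-covered.
\end{coro}

At the other extreme, condition (C1) can be dropped.

\begin{coro}\label{cor_graph}
An Anosov flow on a graph manifold is a base if and only if it satisfies {\rm(C2)} and {\rm(C3)}. In particular, no totally periodic Anosov flow is a base. This includes the flow of Bonatti and Langevin~\cite{BL}.
\end{coro}

A flow on a graph manifold is \emph{totally periodic} if each Seifert piece has a periodic regular fiber. These flows have finite free homotopy classes, and were proposed in~\cite{PZ} as candidate bases.

\begin{rema}
Condition (C2) excludes the scalloped regions of~\cite{BF}. Condition (C3) forbids two adjacent free Seifert pieces over hyperbolic orbifolds. For a periodic piece whose neighbors are all free, it also requires the Euler number, relative to the neighboring fibers, to be zero.
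\end{rema}

The existence part of Theorem~\ref{thm_main} rests on a result which holds in every dimension. A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Let $q$ be a homomorphism from a finite index subgroup of $\pi_1(M)$ to a finitely generated group $\Gamma$, and let $f\colon\wt M\to\Gamma$ be a $q$-equivariant coarsely Lipschitz map. We say that $\varphi^t$ is \emph{quasigeodesic in $\Gamma$} if, for some such $q$, the paths $t\mapsto f(\wt\varphi^tx)$ are quasigeodesics with constants independent of $x$.

\begin{theo}\label{thm_exist}
Let $\varphi^t$ be a flow on a closed manifold which is quasigeodesic in a cubulated Gromov hyperbolic group. Then $\varphi^t$ is the base of a fiberwise affine Anosov flow.
\end{theo}

The closest earlier result is due to Zhang~\cite{Zh}, who extended Tomter's construction to quasigeodesic flows over arithmetic hyperbolic 3-manifolds defined over imaginary quadratic fields. Theorem~\ref{thm_exist} has no arithmetic hypothesis. For instance, by~\cite{KM,BW}, it applies to the geodesic flow of every closed hyperbolic 3-manifold. The price is that we get no useful bound on the dimension of the fiber.

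\begin{question}
Is there $d_0$ such that every 3-dimensional base has a fiberwise Anosov flow with fiber of dimension at most $d_0$?
\end{question}

In Section~\ref{sec_obs} we show that (C1), (C2) and (C3) are necessary. Theorem~\ref{thm_exist} is proved in Section~\ref{sec_exist}. In Section~\ref{sec_suff} we show that the three conditions imply its hypothesis, and we deduce the corollaries. Throughout, $|g|$ is a word length and $C$ is a constant which may change from line to line.

\section{Obstructions to fiberwise Anosov flows}\label{sec_obs}

\subsection{Definitions and monodromy}

An \emph{affine torus bundle} $E\to M$ has fiber $\TT^d$, $d\ge1$, and structure group $SL(d,\ZZ)\ltimes\TT^d$. A smooth flow $\Phi^t$ on $E$ which covers $\varphi^t$ is \emph{fiberwise Anosov} if the tangent bundle to the fibers has an invariant splitting $V^s\oplus V^u$ with
$$
\|D\Phi^t|_{V^s}\|\le C\lambda^t,\qquad \|D\Phi^{-t}|_{V^u}\|\le C\lambda^t\qquad(t\ge0)
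$$
for some $\lambda\in(0,1)$. It is \emph{fiberwise affine} if it maps fibers to fibers affinely. If $\varphi^t$ is Anosov then so is $\Phi^t$~\cite[Proposition 2.4]{BBGH}. Its weak stable leaves submerse onto those of $\varphi^t$ and cut the fibers along the leaves of $V^s$. The same holds for the unstable leaves.

In this section $\Phi^t$ is a fiberwise Anosov flow, not necessarily fiberwise affine, over a 3-dimensional Anosov flow. Recall that $\wt M\cong\RR^3$, so that $G$ is torsion-free. We pull $E$ and $\Phi^t$ back to $\wt M\times\TT^d$. The action of $G$ on the homology of the fiber is a representation $\rho\colon G\to SL(d,\ZZ)$.

Suppose that $b\in G$ translates a lifted orbit $\beta$ forward by time $\tau>0$. On a fiber over $\beta$, the map $b^{-1}\Phi^\tau$ is an Anosov diffeomorphism with linear part $\rho(b)^{-1}$. By the theorem of Franks and Manning~\cite{Fr,Ma}, this linear part is hyperbolic, and the diffeomorphism is conjugate to it by a homeomorphism homotopic to the identity. Thus $\rho(b)$ is hyperbolic for every periodic $b$. We denote its expanding and contracting subspaces by $E^+(b)$ and $E^-(b)$. Both are nonzero.

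Let $\cF^s(\beta)\subset\wt M$ be the weak stable leaf of $\beta$, which is a plane. For $z\in\cF^s(\beta)$ there is a homeomorphism $h_z^+\colon\TT^d_z\to\TT^d$, homotopic to the identity and continuous in $z$, which takes the leaves of $V^s$ to the translates of $E^+(b)$. Indeed, at one point of $\beta$ we can use the conjugacy. We transport it over the plane by lifting the two coordinate vector fields to leafwise smooth vector fields tangent to the weak stable leaves of $\Phi^t$. Likewise, if $a$ translates $\alpha$ forward and $z\in\cF^u(\alpha)$, there is a homeomorphism $h^-_z$ which takes the leaves of $V^u$ to the translates of $E^-(a)$.

\subsection{Heteroclinic fibers and condition (C1)}

The volume estimate below is a version, for arbitrary orbit segments, of the entropy estimate which Paulet and Zhang~\cite{PZ} use for periodic orbits.

\begin{prop}\label{prop_hetero}
Suppose that $a$ and $b$ translate the orbits $\alpha$ and $\beta$ forward. If $\cF^u(\alpha)$ meets $\cF^s(\beta)$, then $\RR^d=E^-(a)\oplus E^+(b)$. Moreover, $\varphi^t$ satisfies {\rm(C1)}.
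\end{prop}

\begin{proof}
Consider $z\in\cF^u(\alpha)$, $t\ge0$ and $g\in G$ such that $z'=g^{-1}\wt\varphi^tz$ lies in $\cF^s(\beta)$. Put $F=g^{-1}\Phi^t\colon\TT^d_z\to\TT^d_{z'}$. Let $\pi_a$ and $\pi_b$ be the projections of $\RR^d$ onto $\RR^d/E^-(a)$ and $\RR^d/E^+(b)$. Lift all maps to the universal covers of the fibers, and define
$$
\Psi=(\pi_a\circ h_z^-,\ \pi_b\circ h^+_{z'}\circ F),\qquad \Psi_0=(\pi_a,\ \pi_b\circ\rho(g)^{-1}).
$$
The target has dimension $d$, and $\Psi(p+m)=\Psi(p)+\Psi_0(m)$ for $m\in\ZZ^d$. The first component of $\Psi$ locally determines the leaf of $V^u$, and the second the leaf of $V^s$. Hence $\Psi$ is a local homeomorphism. It is therefore the developing map of a translation structure on a closed manifold. Such a structure is complete, so $\Psi$ is a homeomorphism. Since $\Psi-\Psi_0$ is bounded, $\Psi_0$ is an isomorphism. Taking $t=0$ and $g=1$ gives the first claim.

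The weak stable leaves of periodic orbits have dense union in $M$, and so do their weak unstable leaves. By shadowing, there are then compact sets $K^u,K^s\subset\wt M$, contained in finitely many periodic unstable and stable leaves respectively, with the following property. Up to a deck transformation, a bounded displacement and a bounded change of duration, every orbit segment runs from a point $z\in K^u$ to a point $\wt\varphi^tz\in gK^s$, for some $g\in G$. It suffices to prove that $t\le C|g|+C$ for such segments.

Fix Lebesgue measures on the finitely many quotients of $\RR^d$ involved. The volume of $\TT^d_z$ in its translation structure is $|\det\Psi_0|\le Ce^{C|g|}$. Now fix a small $\delta>0$. For $p\in\TT_z^d$, let $R_p$ be the local product of the vertical discs $W^s_\delta(p)$ and $F^{-1}W^u_\delta(Fp)$. Then
$$
\Psi(R_p)=\pi_ah^-_z\big(W^s_\delta(p)\big)\times\pi_bh^+_{z'}\big(W^u_\delta(Fp)\big).
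$$
The homeomorphisms $h^-_z$ and $h^+_{z'}$ range over compact families, so the volume of $R_p$ is bounded below by a positive constant.

The points of $R_p$ stay $C\delta$-close to the orbit of $p$ during the time interval $[0,t]$. A $(t,3C\delta)$-separated set thus gives disjoint rectangles. Since $V^u$ is uniformly expanded, a local leaf of $V^u$ contains such a set with at least $\lambda^{-t}/C$ points. Hence $\lambda^{-t}\le Ce^{C|g|}$.
\end{proof}

\subsection{Chains of lozenges}

The orbit space $\cO$ of $\wt\varphi^t$ is a plane with two transverse foliations by properly embedded lines. Let $G^+$ be the finite index normal subgroup which preserves their orientations. The two leaves through a point cut $\cO$ into four open \emph{quadrants}. A \emph{lozenge} with corners $x$ and $y$ is an open product region bounded by two half-leaves of $x$ and two half-leaves of $y$, with its other two vertices at infinity. A quadrant of $x$ contains at most one lozenge with corner $x$. A leaf which meets a lozenge crosses a leaf of each corner.

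We use the following results of Barbot and Fenley; see~\cite{Fe2} and~\cite[Section 2]{BF}.
\begin{itemize}
\item The stabilizer of a leaf is cyclic, and each of its nontrivial elements fixes exactly one point of the leaf.
\item Any two fixed points of $a\in G^+\setminus\{1\}$ are joined by a finite chain of lozenges whose corners are fixed by $a$. We call these \emph{$a$-lozenges}.
\item The element $a$ translates the two corners of an $a$-lozenge in opposite directions.
\end{itemize}
The last fact and Proposition~\ref{prop_hetero} give the following.

\begin{lemm}\label{lem_both}
If a leaf through a fixed point of $b\ne1$ crosses a leaf of each corner of an $a$-lozenge, then one of $E^\pm(b)$ is complementary to both $E^+(a)$ and $E^-(a)$.
\end{lemm}

The next lemma produces such leaves.

\begin{lemm}\label{lem_plane}
Let $a,h\in G^+\setminus\{1\}$ commute and not be commensurable, and suppose that $a$ has a fixed point in $\cO$. Let $\cC\subset\cO$ be nonempty, connected and $h$-invariant. Then one of the following holds:
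\begin{enumerate}
\item $\cC$ meets a leaf through a fixed point of $a$;
\item a leaf through a fixed point of $h$ crosses a leaf of each corner of an $a$-lozenge.
\end{enumerate}
\end{lemm}

\begin{proof}
Leaves through distinct fixed points of $a$ are disjoint, since an intersection point would be a second fixed point on a leaf. In particular the fixed points do not accumulate. It also follows that, for an $a$-lozenge with corners $x$ and $y$, the quadrants of $x$ and of $y$ which contain the lozenge cover $\cO$. Along a chain without backtracking, the forward quadrants are therefore strictly nested. So the fixed points of $a$ and the $a$-lozenges form a tree.

No nontrivial power of $h$ fixes a vertex of this tree, so $h$ translates along an axis $(x_i)_{i\in\ZZ}$. Let $Q_i^\pm$ be the quadrant of $x_i$ which contains $x_{i\pm1}$. Then $Q_i^+\ne Q_i^-$ and $Q_i^+\cup Q_{i+1}^-=\cO$.

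Assume that the first alternative fails. Then $\cC$ lies in a single quadrant of each $x_i$. If $\cC\not\subset Q_i^+$, then $\cC\subset Q^-_{i+1}$, and so $\cC\not\subset Q_{i+1}^+$. By induction and $h$-invariance, $\cC\subset Q_j^-$ for all $j$ in that case. After reversing the indices if necessary, we may thus assume that
$$
\cC\subset K:=\bigcap_iQ_i^+=\bigcap_i\overline{Q_i^+}.
$$
The complement $U$ of $K$ is open and connected.

Take a small product box around a point $z\in\partial U$. For all large $i$ the box meets $\partial Q_i^+$ and does not contain $x_i$. So $\partial Q_i^+$ crosses it along one plaque. These plaques are disjoint, hence belong to the same foliation, and they converge monotonically to the plaque of $z$. Thus $U$ meets the box in exactly one side of that plaque. Consequently $\partial U$ is a locally finite union of disjoint complete leaves. As leaves separate $\cO$ and $U$ is connected, each component of $K$ is bounded by a single leaf.

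The component which contains $\cC$ is $h$-invariant, so $h$ fixes a point $z$ of its boundary leaf. The other leaf through $z$ crosses $\partial Q_i^+$ for all large $i$. This is the second alternative.
\end{proof}

\subsection{Necessity of conditions (C2) and (C3)}

Suppose that $a$ and $b$ are commuting periodic elements which are not commensurable. Passing to powers, we may assume that they lie in $G^+$ and have fixed points. Apply Lemma~\ref{lem_plane} with $h=b$ and with $\cC$ a fixed point of $b$. The first alternative is impossible, because leaf stabilizers are cyclic. By Lemma~\ref{lem_both}, one of $E^\pm(b)$ meets both $E^+(a)$ and $E^-(a)$ trivially. But this subspace is nonzero and $\rho(a)$-invariant, so it is the sum of these two intersections. This contradiction proves (C2).

For (C3), let $a$ be periodic and define
$$
\chi(g)=\log\big|\det\big(\rho(g)|_{E^+(a)}\big)\big|,\qquad g\in Z(a).
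$$
Then $\chi(a)>0$. Let $h\in Z(a)$ be a free fiber. To prove that $\chi(h)=0$, we may assume that $a,h\in G^+$ and that $a$ has a fixed point.

We first find $g\in Z(h)$ such that $b=gag^{-1}$ is not commensurable with $a$. Let $g_1,g_2\in Z(h)$ generate a free group of rank two. If neither works, then $g_ia^kg_i^{-1}=a^{l_i}$ for some $k\ne0$, and the eigenvalues of $\rho(a)$ force $l_i=\pm k$. So $G$ contains $\la g_1^2,g_2^2\ra\times\la a^k,h\ra$, and hence a copy of $\ZZ^3$ of infinite index. This is impossible for an aspherical 3-manifold.

Let $\cC$ be the union of the fixed points of $b$ and the $b$-lozenges. It is connected and $h$-invariant. As $h$ has no fixed point, Lemma~\ref{lem_plane} gives a leaf through a fixed point of $a$ which meets $\cC$. This leaf contains no fixed point of $b$, so it meets a $b$-lozenge. By Lemma~\ref{lem_both}, the spaces $E^+(b)$, $E^-(b)$ and one of $E^\pm(a)$ are pairwise complementary. All three are $\rho(h)$-invariant, and $\det\rho(h)=1$. So the three values of $\log|\det\rho(h)|$ on them add up to zero in pairs, and they all vanish. Hence $\chi(h)=0$, which proves (C3).

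\section{Proof of Theorem~\ref{thm_exist}}\label{sec_exist}

We call a quadratic form of signature $(n-1,1)$ \emph{Lorentzian}. The torus bundle will come from the following representation.

\begin{prop}\label{prop_rep}
Let $\Gamma$ be an infinite cubulated hyperbolic group. There are an even Lorentzian lattice $\Lambda$ of some rank $n\ge3$, a finite index subgroup $\Gamma'<\Gamma$ and a homomorphism $\Gamma'\to O(\Lambda)$ whose orbit maps to $\bH^{n-1}$ are quasi-isometric embeddings.
\end{prop}

Douba, Fl\'echelles, Weisman and Zhu~\cite{DFWZ} constructed integral projective Anosov representations of such groups from Vinberg's reflection groups. That does not suffice here, as we need the Lorentzian signature. We also attach a vector to each hyperplane, but we replace the reflections by approximate bendings of a lattice. The idea of assembling a finite index subgroup from approximate local moves, by counting and matching, goes back to Bowen~\cite{Bo} and to Kahn and Markovic~\cite{KM}.

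\subsection{A Lorentzian form adapted to the hyperplanes}

Let $X$ be the cube complex and $\cH$ its set of hyperplanes. Hyperplane stabilizers are quasiconvex. For each $R$ there are finitely many orbits of pairs of hyperplanes at distance at most $R$. After passing to a finite index subgroup of $\Gamma$, we have the following results.
\begin{itemize}
\item Every quasiconvex subgroup is an intersection of finite index subgroups, and is a retract of one of them (Agol~\cite{Ag}, Haglund and Wise~\cite[Sections 6 and 7]{HW}).
\item Let $H_1,H_2$ be quasiconvex, and let $A_i<H_i$ be finite index subgroups which contain $D=H_1\cap H_2$. If all elements of $A_i\setminus D$ are long enough, then $\la A_1,A_2\ra$ is quasiconvex and equal to $A_1*_DA_2$ (Gitik~\cite{Gi}; see also~\cite{MS}).
\end{itemize}
We also use the theorem of Lubotzky and Shalom~\cite{LS} that every unitary representation of a finitely generated free group is weakly contained in the sum of those with finite image. By inducing, the same holds for virtually free groups.

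\begin{lemm}\label{lem_gram}
There is $b>0$ with the following property. For every $R\ge1$ there are a finite index subgroup $\Gamma_0<\Gamma$, a rational Lorentzian space $V$, and vectors $e\in V$ and $v_s\in V$, $s\in S:=\Gamma_0\backslash\cH$, such that
\begin{enumerate}
\item $\la e,e\ra=\la e,v_s\ra=-1$ and $\la v_s,v_s\ra=b$;
\item two distinct hyperplanes at distance at most $R$ have distinct classes $s,s'\in S$; moreover $\la v_s,v_{s'}\ra=0$ if they cross, and $\la v_s,v_{s'}\ra\le-1/2$ if they do not.
\end{enumerate}
\end{lemm}

The point is that $b$ does not depend on $R$.

\begin{proof}
Call a real kernel on a set with a group action \emph{finite} if it is positive semidefinite, invariant under the group, and invariant under a finite index subgroup acting on one variable alone.

Fix an orbit $o$ of unordered crossing pairs, with representative $\{h_1,h_2\}$. Let $H_i$ be the stabilizer of $h_i$. Since $D=H_1\cap H_2$ is an intersection of finite index subgroups, there is a quasiconvex subgroup $A=A_1*_DA_2$ as above. The graph with vertex set $\Gamma/A_1\sqcup\Gamma/A_2$ and edge set $\Gamma/D$ is a forest, made of translates of the Bass--Serre tree $T$ of $A$. The map $p(\gamma A_i)=\gamma h_i$ has fibers of bounded size, and it takes the edges onto the pairs in $o$.

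For $0<\varepsilon<1$, consider the kernel $\varepsilon^{d(z,z')}$ on the forest, with value zero between distinct components. It is positive semidefinite, since it is the probability that $z$ and $z'$ are connected in Bernoulli percolation. We claim that it is a pointwise limit of finite kernels.

First work on $T$, with the group $A$. Given finitely many pairs of vertices, choose a finite quotient $\pi$ of $\Gamma$ which separates from $D$ the letters of the corresponding reduced words. The map from $T$ to the tree of the virtually free group $\pi(A_1)*_{\pi(D)}\pi(A_2)$ preserves the distances of these pairs. On the latter tree, our kernel is given by the matrix coefficients of two vectors fixed by the finite groups $\pi(A_1)$ and $\pi(A_2)$. Approximate these coefficients by those of two vectors in a representation with finite image, average the two vectors over the respective finite groups, and take real parts. This proves the claim on $T$. Next, pull the representation back by a retraction to finite index subgroups $\Gamma_j<\Gamma$ which decrease to $A$, and induce from $\Gamma_j$ to $\Gamma$. The resulting finite kernels converge to the extension by zero to the forest. This proves the claim.

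Sum such a finite kernel over the fibers of $p$, and divide by $\varepsilon n_o$, where $n_o\ge1$ is the number of edges above a pair in $o$. If the approximation is good enough, we get a finite kernel $P_o$ on $\cH$ with $P_o(h,h)=O(1/\varepsilon)$ and
$$
P_o(h,h')=\mathbf 1_{\{h,h'\}\in o}+O(\varepsilon)\qquad\text{if }h\ne h'\text{ and }d(h,h')\le R.
$$
The implied constants depend neither on $\varepsilon$ nor on $R$. The square matrix $(P_o(o'))$ is $I+O(\varepsilon)$. So for a small $\varepsilon$, independent of $R$, there are $\lambda_o\in[1/2,2]$ such that $P=\sum\lambda_oP_o$ equals $1$ on crossing pairs and $|P|\le1/4$ on disjoint pairs at distance at most $R$. Its diagonal is bounded by an integer $b$ independent of $R$.

Choose a normal subgroup $\Gamma_0$ of finite index so that $P$ descends to $S$ and distinct hyperplanes at distance at most $R$ have distinct classes. The latter is possible because hyperplane stabilizers are intersections of finite index subgroups. Raise the diagonal of the matrix $P$ to $b+1$, which makes it positive definite. Then perturb its irrational entries slightly to make it rational. Let $V$ be the orthogonal sum of $(\QQ^S,P)$, with basis $(e_s)$, and a line $\QQ e$ with $\la e,e\ra=-1$. The vectors $v_s=e+e_s$ satisfy $\la v_s,v_{s'}\ra=P(s,s')-1$, as required.
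\end{proof}

\subsection{Bending a lattice}

For $n\equiv2\pmod8$, let $\Lambda$ be the even unimodular Lorentzian lattice of rank $n$. It is alone in its genus. Let $\Theta<O(\Lambda)$ be the principal congruence subgroup of level $3$. Let $N$ be an even Lorentzian lattice of rank $r$, with $n>2r+2$. As $\Theta$ is torsion-free, it acts freely on the isometric embeddings $N\to\Lambda$, which we do not require to be primitive. Siegel's formula~\cite{Si,We} says that the number of orbits is
\begin{equation}\label{eq_siegel}
a(N)=c_n\,\omega_{n-1}\cdots\omega_{n-r+1}\,|\det N|^{(n-r-1)/2}\prod_p\alpha_p(N).
\end{equation}
Here $c_n>0$ depends only on $n$, $\omega_k$ is the area of the unit sphere of $\RR^k$, and $\alpha_p(N)$ is the $p$-adic density of solutions of the equations which prescribe $\la x_i,x_i\ra/2$ and $\la x_i,x_j\ra$, $i<j$.

The densities will play no role. Indeed, $\Lambda\otimes\ZZ_p$ is a sum of hyperbolic planes, so Fourier inversion writes $\alpha_p(N)$ as a sum over the symmetric $r\times r$ matrices $B$ with entries in $\QQ_p/\ZZ_p$. The term $B=0$ is $1$, and the term $B$ has modulus $(\#B\ZZ_p^r)^{-n/2}$. Hence
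$$
|\alpha_p(N)-1|\le\sum_{k\ge1}p^{k(r(r+1)-n)/2}.
$$
So $\prod_p\alpha_p(N)\to1$ as $n\to\infty$, uniformly over all $N$ of a given rank.

\begin{lemm}\label{lem_bend}
Let $L$ be an even Lorentzian lattice of rank $m\ge2$. Let $\cU\subset L\otimes\QQ$ be a nonempty finite union of $O(L)$-orbits of vectors of positive norm. Multiply the form of $L$ by $n^2$. If $n$ is large, there are a finite index subgroup $\Delta<O(L)$, a nonempty set $\cE$ of isometric embeddings $L\to\Lambda$, and involutions $\sigma_u$, $u\in\cU$, of $\Omega=\cE\times\{0,1\}$ such that
\begin{enumerate}
\item $\cE$ is invariant under $\Theta$ on the left and under $\Delta$ on the right;
\item $\sigma_u$ commutes with $\Theta$, and $\sigma_{gu}(\xi)g=\sigma_u(\xi g)$ for $\xi\in\Omega$ and $g\in\Delta$;
\item the embeddings $\iota,\iota'$ underlying $\xi$ and $\sigma_u\xi$ agree on $u^\perp$, and $\la\iota u,\iota'u\ra\le\la u,u\ra/2$.
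\end{enumerate}
\end{lemm}

\begin{proof}
We write $n^{O(1)}$ for a factor between $n^{-C}$ and $n^C$, where $C$ depends only on the data before rescaling.

Let $\Delta=\{g\in O(L):(g-1)L^*\subset3L\}$, where $L^*$ is the dual of the rescaled lattice. Its index is $n^{O(1)}$. So a set $\cU_0$ of representatives of $\Delta\backslash\cU$ has size $k=n^{O(1)}$. For $g\in\Delta$ and an embedding $\iota$, let $g_\iota$ act as $\iota g\iota^{-1}$ on $\iota(L)$ and trivially on its orthogonal complement. The orthogonal projection of $\Lambda$ to the span of $\iota(L)$ lies in $\iota(L^*)$. Hence $g_\iota\in\Theta$. As $\iota g=g_\iota\iota$, every $\Theta$-invariant set of embeddings is $\Delta$-invariant.

Let $I$ be the finite set of $\Theta$-orbits of embeddings of $L$. For $u\in\cU_0$ put $L_u=L\cap u^\perp$, and write $L=L_u\oplus\ZZ z$ as a group. The component of $z$ along $u$ has norm $\delta=\det L/\det L_u$, and $n^2/C\le\delta\le Cn^2$. Restriction to $L_u$ partitions $I$ into at most $a(L_u)$ classes, which we call \emph{$u$-classes}. Since $\Theta$ acts freely on the embeddings of $L_u$, a $u$-class is identified with the set of extensions of one such embedding. By~\eqref{eq_siegel},
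$$
F_u:=a(L)/a(L_u)=\omega_n\delta^{n/2}n^{O(1)}.
$$
Since $\omega_n\ge n^{-n/2}$, we have $F_u\ge2^n$ for large $n$.

Call two extensions $\iota,\iota'$ of the same embedding of $L_u$ \emph{$u$-close} if $\la\iota u,\iota'u\ra>\la u,u\ra/2$. If they are $u$-close and distinct, then $\iota(L)$ and $\iota'z$ span a Lorentzian lattice of rank $m+1$, whose determinant has modulus at most $\frac34\delta|\det L|$. Its Gram matrix is determined by the integer $\la\iota z,\iota'z\ra$, which takes at most $2\delta+1$ values. By~\eqref{eq_siegel} again, the number of $u$-close ordered pairs in $I$ is at most
$$
|I|\Big(1+\omega_n\big(\tfrac34\delta\big)^{n/2}n^{O(1)}\Big)\le\frac{|I|F_u}{16k^2}
$$
for large $n$.

Delete from $I$ every point which, for some $u\in\cU_0$, is $u$-close to more than $F_u/(8k)$ points. This removes at most $|I|/2$ points. Then, as long as some $u$-class has a nonzero number of remaining points which is less than $F_u/(4k)$, delete these points. Each class is emptied at most once, so this removes at most $\sum_ua(L_u)F_u/(4k)=|I|/4$ further points. The remaining set $I'$ is nonempty, and each of its points is $u$-close to at most half of the points of its $u$-class in $I'$.

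Take two copies of a $u$-class of $I'$, and join the pairs which are not $u$-close. Every vertex of this bipartite graph is joined to at least half of the other side. By Hall's theorem the graph has a perfect matching. Let $\cE$ be the union of the orbits in $I'$. The matchings define $\Theta$-equivariant involutions $\sigma_u$ of $\Omega$, for $u\in\cU_0$, which satisfy the third property.

If $g\in\Delta$ fixes $u$, then $g_\iota$ depends only on the restriction of $\iota$ to $u^\perp$. Therefore $\sigma_u(\xi g)=\sigma_u(g_\iota\xi)=g_\iota\sigma_u(\xi)=\sigma_u(\xi)g$. So the formula in the second property extends $\sigma$ consistently from $\cU_0$ to $\cU$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_rep}}

Fix a large $R$, to be specified later, and apply Lemma~\ref{lem_gram}. Label each edge of $X$ by the class in $S$ of its dual hyperplane. We treat the labels one at a time. At each stage we have a finite index subgroup $\Gamma'<\Gamma_0$, a rational Lorentzian space $V'$, a representation $\rho\colon\Gamma'\to O(V')$ which preserves a lattice, and isometric embeddings $f_x\colon V\to V'$ indexed by the vertices of $X$. They satisfy $f_{\gamma x}=\rho(\gamma)f_x$ and the following two properties.
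\begin{enumerate}
\item[(i)] If the edge $xy$ has label $s$, then $f_x=f_y$ on $v_s^\perp$. If $s$ is untreated, then $f_x=f_y$.
\item[(ii)] Each edge carries a number $t$, which is $0$ if its label $s$ is untreated and lies in $[1/2,2]$ otherwise. Associate with the edge the operator $T(w)=w-(t/b)\la w,v_s\ra v_s$ on $V$. If an edge path from $x$ to $y$ has distinct labels and operators $T_1,\dots,T_k$, then
$$
\la f_xw,f_yw'\ra=\la w,T_1\cdots T_kw'\ra\qquad(w,w'\in V).
$$
\end{enumerate}
Initially $V'=V$, $\rho$ is trivial and every $f_x$ is the identity.

Let $s$ be untreated. The hyperplanes with label $s$ are disjoint, so they are dual to a tree. For such a hyperplane $h$, put $u_h=f_x(v_s)$, where $x$ is an endpoint of an edge dual to $h$. By (i) this does not depend on $x$, because $v_s\perp v_{s'}$ whenever a hyperplane with label $s'$ crosses $h$. The vectors $u_h$ form finitely many $\rho(\Gamma')$-orbits. Apply Lemma~\ref{lem_bend} to an even $\rho$-invariant lattice $L\subset V'$ and to the $O(L)$-orbits of these vectors.

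Consider the families $(\xi_x)$ in $\Omega$ such that $\xi_y=\sigma_{u_h}\xi_x$ if the edge $xy$ is dual to a hyperplane $h$ with label $s$, and $\xi_y=\xi_x$ for all other edges. Such a family is freely determined by its value at one vertex. So $\Theta$ acts on these families freely, with finitely many orbits. The formula $(\gamma\xi)_x=\xi_{\gamma^{-1}x}\rho(\gamma)^{-1}$ defines a commuting action of $\rho^{-1}(\Delta)$. Fix one family, with underlying embeddings $\iota_x$. A finite index subgroup $\Gamma''$ preserves its $\Theta$-orbit, and this gives a homomorphism $\rho'\colon\Gamma''\to\Theta$ such that
$$
\iota_{\gamma x}\,\rho(\gamma)=\rho'(\gamma)\,\iota_x .
$$
Divide the form of $\Lambda\otimes\QQ$ by $n^2$ and put $f'_x=\iota_xf_x$. These maps are $\rho'$-equivariant and satisfy (i).

For an edge $zz'$ with label $s$, dual to $h$, define $t$ by $\la\iota_zu_h,\iota_{z'}u_h\ra=(1-t)b$. Both vectors lie in the positive definite space $\iota_z(u_h^\perp)^\perp$, so $t\in[1/2,2]$. Suppose that $zz'$ is the only edge with label $s$ on a path from $x$ to $y$. Then $\iota_x=\iota_z$ and $\iota_y=\iota_{z'}$, whence
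$$
\la f'_xw,f'_yw'\ra=\la f_xw,f_yw'\ra-\frac tb\,\la f_xw,f_zv_s\ra\,\la f_{z'}v_s,f_yw'\ra .
$$
Applying (ii) for $f$ to the three products on the right gives (ii) for $f'$. Paths without the label $s$ are not affected. This completes the induction.

When all labels are treated, the points $p_x=f_x(e)$ lie on the unit hyperboloid. Adjacent vertices satisfy $1\le-\la p_x,p_y\ra\le1+2/b$, so all the $p_x$ lie on one sheet $\bH^{n-1}$. Take an edge geodesic of length $k\le R$ from $x$ to $y$. Its labels $s_1,\dots,s_k$ are distinct, and the numbers $g_{ij}=-\la v_{s_i},v_{s_j}\ra$, $i\ne j$, are nonnegative. Expanding (ii) gives
$$
\cosh d(p_x,p_y)=1+\sum_{r\ge1}\ \sum_{j_1<\dots<j_r}\frac{t_{j_1}\cdots t_{j_r}}{b^r}\,g_{j_1j_2}\cdots g_{j_{r-1}j_r}.
$$
By Dilworth's theorem, at least $k/\dim X$ of the hyperplanes crossed are pairwise disjoint, and for these $g_{ij}\ge1/2$. Keeping only the corresponding terms, we obtain
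$$
\cosh d(p_x,p_y)\ge\Big(1+\frac1{4b}\Big)^{k/\dim X}.
$$
Thus edge geodesics map to $R$-local quasigeodesics, with constants independent of $R$. The hyperbolicity constant of $\bH^{n-1}$ does not depend on $n$. So, if $R$ was chosen large enough, the local-to-global principle shows that $x\mapsto p_x$ is a quasi-isometric embedding. \qed

\subsection{The torus bundle}

We now prove Theorem~\ref{thm_exist}. Tomter~\cite{To} and Zhang~\cite{Zh} use the multiplication in a quaternion algebra. We use a Clifford algebra, as Kuga and Satake~\cite{KS} do in another signature.

Let $\cA$ be the Clifford algebra of $\Lambda\otimes\RR$, and let $\cA_\ZZ\subset\cA$ be that of $\Lambda$. The spin group acts on $\cA$ by left multiplication. An isogeny takes arithmetic groups to arithmetic groups~\cite[Theorem 4.1]{PR}, and these are virtually torsion-free. So a finite index subgroup of $O(\Lambda)$ lifts to a subgroup of the spin group which preserves $\cA_\ZZ$.

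By the hypothesis and Proposition~\ref{prop_rep}, we get a homomorphism from a finite index subgroup $G'<\pi_1(M)$ to this lift, and a continuous equivariant map $f\colon\wt M\to\bH^{n-1}$ which takes the orbits to uniform quasigeodesics. Their endpoints $\eta^\pm(x)$ are distinct isotropic lines, which depend continuously on $x\in\wt M$.

Choose vectors $\eta^\pm$ on these lines with $\eta^+\eta^-+\eta^-\eta^+=1$. Then $\cA=\eta^+\cA\oplus\eta^-\cA$. The element
$$
e^{\ell/2}\eta^+\eta^-+e^{-\ell/2}\eta^-\eta^+
$$
of the spin group translates the geodesic from $\eta^-$ to $\eta^+$ by $\ell$, and it acts on $\eta^\pm\cA$ by the scalar $e^{\pm\ell/2}$. Choose Euclidean norms $\|\cdot\|_p$ on $\cA$, $p\in\bH^{n-1}$, equivariantly under the identity component of the spin group. When $p$ advances by $\ell$ along this geodesic, the norm of a vector of $\eta^\pm\cA$ is multiplied by $e^{\mp\ell/2}$. Norms at points a bounded distance apart are uniformly comparable.

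Give $\{x\}\times\cA$ the norm $\|\cdot\|_{f(x)}$. By the Morse lemma, the flow $(x,w)\mapsto(\wt\varphi^tx,w)$ on $\wt M\times\cA$ uniformly contracts $V^s=\eta^+(x)\cA$ and uniformly expands $V^u=\eta^-(x)\cA$. All of this descends to the finite cover $\wt M/G'$, and gives a flat vector bundle with a parallel lattice. Its direct image on $M$ is again flat, has a parallel lattice, and is hyperbolic over $\varphi^t$. The sum of two copies of it has monodromy in $SL(d,\ZZ)$. Dividing by the lattice, we get a fiberwise affine Anosov flow over $\varphi^t$. \qed

\section{Proof of Theorem~\ref{thm_main}}\label{sec_suff}

By Section~\ref{sec_obs} and Theorem~\ref{thm_exist}, it remains to prove the following.

\begin{prop}\label{prop_quot}
An Anosov flow on a closed 3-manifold which satisfies {\rm(C1)}, {\rm(C2)} and {\rm(C3)} is quasigeodesic in a cubulated hyperbolic group. On a graph manifold, {\rm(C2)} and {\rm(C3)} suffice.
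\end{prop}

\subsection{The torus decomposition}

The hypotheses pass to finite covers and the conclusion descends from them. If $M$ is a solvmanifold or a Seifert manifold then, up to finite covers, the flow is orbit equivalent to a suspension or to a geodesic flow (Plante, Ghys and Barbot; see~\cite[Theorems A and B]{BF}). It is then quasigeodesic in $\ZZ$ or in a surface group. If $M$ is hyperbolic, then $G$ itself is cubulated~\cite{KM,BW}, and (C1) is the conclusion.

By geometrization, and after passing to a finite cover, we may therefore assume the following; see~\cite{AFW}. The manifold $M$ is orientable and has a nontrivial torus decomposition. Each piece is hyperbolic or is a product $\Sigma\times S^1$, where $\Sigma$ is an orientable surface of negative Euler characteristic. The fibers of adjacent Seifert pieces are not commensurable.

From now on, \emph{pieces} and \emph{planes} are the lifts to $\wt M$ of the pieces and of the tori. They are dual to a tree. A Seifert piece is \emph{periodic} if its fiber is periodic, and \emph{free} otherwise. A \emph{block} is a maximal connected union of Seifert pieces, or a plane between two hyperbolic pieces.

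We need two more results of Barbot and Fenley~\cite{Ba}, \cite[Sections 5 and 6]{BF}. First, the stabilizer $T\cong\ZZ^2$ of a plane $\Pi$ contains a periodic element. Second, a finite cover of the torus $\Pi/T$ is homotopic to a union of Birkhoff annuli, whose lifted interiors project injectively onto the disjoint lozenges of a chain. Each lifted orbit either lies in the resulting \emph{Birkhoff plane} or meets it at most once. The homotopy moves points a bounded distance. So, by intersection numbers modulo two, there is $D_0$ such that
\begin{equation}\label{eq_cross}
\parbox{0.84\textwidth}{no orbit passes from one side of a plane $\Pi$ to the other and back through three points at distance more than $D_0$ from $\Pi$.}
\end{equation}

Suppose that a plane lies between two Seifert pieces. By (C2), they are not both periodic. By (C3), they are not both free, since their fibers generate a finite index subgroup of $T$, and $T$ contains a periodic element. So free and periodic pieces alternate in a block.

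\subsection{Orbits near a Seifert piece}

The flow $\wt\varphi^t$ is a proper action of $\RR$, and $M$ is compact. Hence the orbits are \emph{uniformly proper}: a bound on $d(x,\wt\varphi^tx)$ gives a bound on $t$. We will use the elementary fact that a uniformly proper, coarsely Lipschitz path in a tree is a quasigeodesic, with uniform constants.

\begin{lemm}\label{lem_piece}
For each $D$ there is $C$ such that the following holds for every orbit segment $\sigma$ in the $D$-neighborhood of a plane or Seifert piece $Y$.
\begin{enumerate}
\item Suppose that $Y$ is a plane or a periodic piece, and let $a$ be a primitive periodic element in the center of its stabilizer. Then $\sigma$ is a $(C,C)$-quasigeodesic which lies within distance $C$ of $\la a\ra\sigma(0)$.
\item If $Y=\wt\Sigma\times\RR$ is a free piece, then $\sigma$ projects to a $(C,C)$-quasigeodesic in $\wt\Sigma$.
\end{enumerate}
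\end{lemm}

\begin{proof}
Lift to $\wt M$ a sufficiently dense finite subset of $M$. Draw an arrow from $r$ to $r'$ when $\wt\varphi^1r$ is very close to $r'$. Orbit segments are tracked by directed paths and, by shadowing, directed paths are tracked by orbit segments of comparable duration. So directed paths are uniformly proper. By the closing lemma, if a directed path of positive length joins $r$ to $gr$, then $g$ is periodic. We prove the lemma for directed paths. Let $H$ be the stabilizer of $Y$. The vertices near $Y$ form a finite number $k$ of $H$-orbits.

1. Cut a path at its last visit to the $H$-orbit of its first vertex, remove the next arrow, and repeat. This writes it as a concatenation of at most $k$ arrows and at most $k$ paths from a vertex $r$ to a vertex $gr$, with $g\in H$. Each such $g$ is trivial or periodic, and it commutes with $a$. So $g\in\la a\ra$, by (C2). Hence the last vertex is within bounded distance of the $\la a\ra$-orbit of the first. This applies to every initial subpath, and uniform properness finishes the proof.

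2. Write $H=F\times\la h\ra$, with $F$ free and $h$ the fiber. Up to quasi-isometry, the projection is an equivariant map $f$ to the Cayley tree of $F$, which moves by at most some $C_0$ along each arrow. The preimage of a ball is finite modulo $h$. No two vertices of a directed path differ by a power of $h$, since $h$ is not periodic. So it suffices to bound the $f$-diameter of a path in terms of the distance between the images of its endpoints.

If there is no such bound, there are paths whose images run out and back along arbitrarily long segments of the tree. For a vertex $y$ of such a segment, let $r_y$ be the first vertex on the way out, and $r'_y$ the last vertex on the way back, which $f$ takes within $C_0$ of $y$. Apply the pigeonhole principle to widely spaced vertices $y$. We find $y$ and a later vertex $y'=\gamma y$, with $\gamma\in F\setminus\{1\}$, such that
$$
r_{y'}=g\,r_y,\qquad r'_y=g'\,r'_{y'},\qquad g=\gamma h^i,\quad g'=\gamma^{-1}h^j .
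$$
The elements $g$ and $g'$ are periodic and commute. By (C2) they are commensurable, which forces $g'=g^{-1}$. Extend the path from $r_y$ to $r'_y$ backward by translates of its subpath from $r_y$ to $r_{y'}$, and forward by translates of its subpath from $r'_{y'}$ to $r'_y$. We get arbitrarily long directed paths from $g^{-N}r_y$ to $g^{-N}r'_y$. This contradicts uniform properness.
\end{proof}

Fix $D$ and a block $B$ made of Seifert pieces. Replace each orbit segment in the $D$-neighborhood of $B$ by a uniformly Lipschitz path in $B$ at bounded distance from it. We call these paths \emph{tracks}.

\begin{lemm}\label{lem_exc}
A track with both endpoints on a plane $\Pi$ stays within bounded distance of $\Pi$.
\end{lemm}

\begin{proof}
We may assume that the track lies on one side of $\Pi$. Its \emph{depth} is the largest distance from $\Pi$ that it reaches in the dual tree. Distinct planes are uniformly separated. So a track of large depth would violate~\eqref{eq_cross} for a plane at half that depth. Thus the depth is bounded, and we can argue by induction on it.

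Let $Y$ be the piece adjacent to $\Pi$ on the given side. The parts of the track outside $Y$ have both endpoints on a boundary plane of $Y$, and have smaller depth. By induction the whole track stays near $Y$, so Lemma~\ref{lem_piece} applies. If $Y$ is periodic, the track stays near an orbit of the fiber, and that orbit lies in $\Pi$. If $Y$ is free, the track projects to a quasigeodesic with both endpoints on the boundary line below $\Pi$. It stays near this line, so the track stays near $\Pi$.
\end{proof}

\subsection{Hyperbolic quotients of the blocks}

Let $H$ be the stabilizer of a periodic piece. By (C3), and because $H$ is finitely generated, there is a homomorphism $\chi_H\colon H\to\ZZ$ which is nonzero on the fiber and vanishes on the fibers of the adjacent free pieces. If $H$ is the stabilizer of a plane between two hyperbolic pieces, choose any $\chi_H\colon H\to\ZZ$ which is nonzero on a periodic element. Make these choices equivariantly.

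The group $G$ is residually finite; see~\cite{AFW}. Choose decreasing finite index normal subgroups $G_n$ with trivial intersection. In the two cases above, put $K_H=G_n\cap\ker\chi_H$. For a free piece with stabilizer $H$ and fiber $h$, put $K_H=G_n\cap\la h\ra$. If $T$ is the stabilizer of a boundary plane of a Seifert piece, put $K_T=K_H\cap T$. This group is infinite cyclic. If both sides of the plane are Seifert, they give the same group, because $T\cap\ker\chi_H$ on the periodic side is generated by the free fiber.

For a block $B$ with stabilizer $P$, let $P_n$ be the quotient of $P$ by the subgroup generated by the groups $K_H$ of that block. The kernel of $P\to P_n$ lies in $G_n$. We give $P_n$ the image of a fixed finite generating set of $P$.

\begin{prop}\label{prop_block}
The groups $P_n$ are hyperbolic. Fix $o\in B$. For each $D$ there are $C$ and $n_0$ with the following property. If an orbit segment of duration $t$ lies in the $D$-neighborhood of $B$, and its endpoints are within $D$ of $o$ and $go$, with $g\in P$, then
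$$
t\le C|g|_{P_n}+C\qquad\text{for all }n\ge n_0.
$$
In particular $|g|_P\le C|g|_{P_n}+C$, after increasing $C$.
\end{prop}

\begin{proof}
If $B$ is a plane, then $P_n$ is virtually cyclic, and the estimate follows from Lemma~\ref{lem_piece} by applying $\chi_P$.

Otherwise $P_n$ is the fundamental group of a graph of groups with vertex groups $H/K_H$ and edge groups $T/K_T$. For a periodic piece, let $H/K_H$ act on a line by translations, through $\chi_H$. For a free piece, let it act on $\wt\Sigma$, where $\Sigma$ has a hyperbolic metric with geodesic boundary. We choose the length of a boundary curve which faces a periodic piece to be the positive generator of the corresponding group $\chi_H(T)$. Glue these surfaces and lines equivariantly along the Bass--Serre tree. The result is a CAT$(-1)$ space $X_n$, on which $P_n$ acts properly and cocompactly. So $P_n$ is hyperbolic. There is an equivariant map $f\colon B\to X_n$, with Lipschitz constant independent of $n$, which projects each free piece to its surface and takes each periodic piece to its line.

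Let $\sigma$ be a track of duration $t$ from $p$ to $p'$. It suffices to show that $t\le Cd(f(p),f(p'))+C$ for large $n$. Let $Y_1,\dots,Y_k$ be the pieces along the geodesic of the dual tree from $p$ to $p'$, and let $\Pi_j=Y_j\cap Y_{j+1}$. Cut $\sigma$ at the first time it meets each $\Pi_j$. By Lemma~\ref{lem_exc}, the $j$-th subpath $\sigma_j$ stays within bounded distance of $Y_j$.

We claim that, for $n$ large and independent of $\sigma$, the sequence $(Y_j)$ does not backtrack in the Bass--Serre tree of $P_n$. At a free piece this is clear, since $K_H$ preserves every boundary plane. At a periodic piece $Y_j$, the planes $\Pi_{j-1}$ and $\Pi_j$ are at bounded distance, by Lemma~\ref{lem_piece}. There are finitely many such pairs up to the action of $P$. Let $T$ be the stabilizer of $\Pi_{j-1}$. The group $K_H$ can identify the two planes only if $\Pi_j=c\Pi_{j-1}$ with $c\in H\setminus T$ and $c\in G_nT$. Some $\tau\in T$ does not commute with $c$, and $c\in G_nT$ implies $[c,\tau]\in G_n$. This fails for large $n$, which proves the claim.

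For each free piece $Y_j$, let $\alpha_j=f(\Pi_{j-1})$ and $\beta_j=f(\Pi_j)$. If $j=1$ or $j=k$, use the point $f(p)$ or $f(p')$ in place of the missing line. Let $[z_j,z_j']$ be the shortest segment from $\alpha_j$ to $\beta_j$. Distinct boundary lines of a surface are at distance at least some $w>0$. So a uniform quasigeodesic from $\alpha_j$ to $\beta_j$ passes near $z_j$ and then near $z'_j$, and it stays near $\alpha_j$ before and near $\beta_j$ afterwards. By Lemma~\ref{lem_piece}, this applies to $f(\sigma_j)$.

Now cut $\sigma$ only at these passages. We get at most $k+2$ subpaths. Each of them is contained in some $\sigma_j$ with $Y_j$ free, or stays near a periodic piece. In both cases its image under $f$ is a uniform quasigeodesic, by Lemma~\ref{lem_piece} and because $\chi_H$ is nonzero on the fiber. Hence $t\le C(\ell+k)$, where $\ell$ is the length of the broken geodesic from $f(p)$ to $f(p')$ through the points $z_j,z'_j$.

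By the claim, the geodesic of $X_n$ from $f(p)$ to $f(p')$ crosses the same surfaces in the same order, each from $\alpha_j$ to $\beta_j$. So it also passes near all the points $z_j,z_j'$, in order. Its length is therefore at least $\ell-Ck$, and at least $w(k/2-2)$. The estimate follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_quot}}

Let $\Gamma_n$ be the quotient of $G$ by the subgroup generated by all the $K_H$. For large $n$, Thurston's Dehn surgery theorem~\cite{Th} shows that the group of a hyperbolic piece, modulo the groups $K_T$ of its boundary, is the group of a closed hyperbolic orbifold in which the $T/K_T$ embed. So $\Gamma_n$ is the fundamental group of a finite graph of groups. Its edge groups are virtually cyclic, and its vertex groups are virtually free or are closed hyperbolic orbifold groups. The vertex groups are virtually special~\cite{Ag}.

Once we know that $\Gamma_n$ is hyperbolic, the edge groups are quasiconvex, and Wise's quasiconvex hierarchy theorem~\cite[Theorem 13.3]{Wi} shows that $\Gamma_n$ has a cubulated subgroup of finite index. It thus suffices to prove that, for some large $n$, the group $\Gamma_n$ is hyperbolic and the flow is quasigeodesic in it. If $M$ is a graph manifold, then $\wt M$ is a single block and this is Proposition~\ref{prop_block}. Note that we have not yet used (C1) in the toroidal case.

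Suppose now that there is a hyperbolic piece. Then $G$ is hyperbolic relative to the stabilizers of the blocks~\cite{Da,AFW}. Its \emph{cusped space} $\mathcal X$ is the Cayley graph with a combinatorial horoball attached to each peripheral coset~\cite{GM}. Two points of a coset at distance $r$ are joined, in the horoball, by a \emph{regular} geodesic. It consists of two vertical segments and at most three horizontal edges, and it reaches depth $\log_2r+O(1)$. We use the following standard results.
\begin{enumerate}
\item[(R1)] In a relatively hyperbolic group, the peripheral subgroups are undistorted. A quasigeodesic of the Cayley graph with endpoints near a peripheral coset stays near it. If a quasigeodesic $\gamma$ of the cusped space and a quasigeodesic $\omega$ of the Cayley graph have the same endpoints, then every group element on $\gamma$ is near $\omega$. All bounds depend only on the group and the given constants~\cite{DS,Hr}.
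\item[(R2)] Since the kernels of $P\to P_n$ eventually avoid every finite set of nontrivial elements, $\Gamma_n$ is hyperbolic relative to the groups $P_n$ for large $n$~\cite{Os,GM}. There is $\delta\ge1$ such that $\mathcal X$ and the cusped spaces $\mathcal X_n$ of $\Gamma_n$, for large $n$, are all $\delta$-hyperbolic~\cite{AGM}, \cite[Theorem A.43]{Ag}. For each $R$ and all large $n$, the map $\mathcal X\to\mathcal X_n$ is isometric on the $R$-balls centered at group elements.
\end{enumerate}
As the $P_n$ are hyperbolic, $\Gamma_n$ is hyperbolic for large $n$. To estimate lengths, we project geodesics to local geodesics, in the manner of~\cite{AGM}.

Consider an orbit segment of duration $t$. By (C1) it tracks a uniform quasigeodesic of the Cayley graph, which we may assume to run from $1$ to $g$, and $t\le C|g|+C$. Let $\gamma$ be a geodesic of $\mathcal X$ from $1$ to $g$ whose excursions into horoballs are regular. Let $p_0,\dots,p_k$ be the group elements on $\gamma$, and put $u_j=p_j^{-1}p_{j+1}$. Either $u_j$ is a generator, or $\gamma$ makes an excursion from $p_j$ to $p_{j+1}$ and $u_j$ lies in a peripheral subgroup $P$. In the second case, (R1) gives an orbit segment near a block, with endpoints near $p_j$ and $p_{j+1}$. Proposition~\ref{prop_block} then gives
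\begin{equation}\label{eq_exc}
|u_j|_P\le C|u_j|_{P_n}+C
\end{equation}
for $n\ge n_0$, where $C$ and $n_0$ depend neither on the segment nor on $n$.

By~\eqref{eq_exc}, there is $R\ge30\delta$, independent of $n$, with the following property. If an excursion of $\gamma$ is deeper than $R$, then the regular geodesic between the images of its endpoints, in the horoball of $\mathcal X_n$, is deeper than $30\delta$. Project $\gamma$ to $\mathcal X_n$, and replace each excursion deeper than $R$ by this regular geodesic. Call the resulting path $\bar\gamma$.

Consider a subpath of $\bar\gamma$ of length $10\delta$. If it reaches depth more than $20\delta$ in a replaced excursion, then it is a geodesic of the horoball, and no shortcut can leave the horoball. Otherwise it is the image of a subpath of $\gamma$ of depth at most $R$, and it is a geodesic for large $n$, by (R2). Fix such an $n$. Then $\bar\gamma$ is a $10\delta$-local geodesic, and hence a uniform quasigeodesic. In particular $k\le C|g|_{\Gamma_n}+C$.

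Let $\omega$ be a geodesic from $1$ to the image of $g$ in the Cayley graph of $\Gamma_n$. By (R1) for $\Gamma_n$, the image of each $p_j$ is near a point $\omega(s_j)$. Applying (R1) to the initial part of $\bar\gamma$ which ends at $p_{j+1}$, we get $s_j\le s_{j+1}+C$. Therefore
$$
\sum_j|u_j|_{\Gamma_n}\le|g|_{\Gamma_n}+Ck .
$$
The groups $P_n$ are undistorted in $\Gamma_n$. Combining this with~\eqref{eq_exc}, we obtain
$$
|g|\le\sum_j|u_j|\le C\sum_j\big(|u_j|_{\Gamma_n}+1\big)\le C|g|_{\Gamma_n}+C .
$$
Hence $t\le C|g|_{\Gamma_n}+C$, and the flow is quasigeodesic in $\Gamma_n$. This proves Proposition~\ref{prop_quot} and Theorem~\ref{thm_main}. \qed

\subsection{Proofs of Corollaries~\ref{cor_hyp} and~\ref{cor_graph}}

If $M$ is hyperbolic, then centralizers of nontrivial elements are cyclic, so (C2) and (C3) hold. Fenley proved that an Anosov flow on $M$ is quasigeodesic if it is not $\RR$-covered~\cite{Fe3}, and is not quasigeodesic if it is $\RR$-covered~\cite{Fe1}. A quasigeodesic flow on a closed hyperbolic 3-manifold is uniformly quasigeodesic~\cite{Ca}. This proves Corollary~\ref{cor_hyp}.

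The first assertion of Corollary~\ref{cor_graph} follows from Section~\ref{sec_obs}, Proposition~\ref{prop_quot} and Theorem~\ref{thm_exist}. For a totally periodic flow, the fibers on the two sides of a torus of the decomposition are periodic, commute, and are not commensurable. So (C2) fails. \qed

\begin{thebibliography}{DFWZ}

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[AGM]{AGM} I. Agol, D. Groves, J. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[Ba]{Ba} T. Barbot, \emph{Mise en position optimale de tores par rapport \`a un flot d'Anosov}, Comment. Math. Helv. 70 (1995).

\bibitem[BF]{BF} T. Barbot, S. Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. 17 (2013).

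\bibitem[BBGH]{BBGH} T. Barthelm\'e, C. Bonatti, A. Gogolev, F. Rodriguez Hertz, \emph{Anomalous Anosov flows revisited}, Proc. London Math. Soc. 122 (2021); arXiv:1712.07755.

\bibitem[BW]{BW} N. Bergeron, D. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

\bibitem[BL]{BL} C. Bonatti, R. Langevin, \emph{Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem[Bo]{Bo} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem[Ca]{Ca} D. Calegari, \emph{Universal circles for quasigeodesic flows}, Geom. Topol. 10 (2006).

\bibitem[Da]{Da} F. Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).

\bibitem[DFWZ]{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman, F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

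\bibitem[DS]{DS} C. Dru\c{t}u, M. Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem[FG]{FG} F. T. Farrell, A. Gogolev, \emph{On bundles that admit fiberwise hyperbolic dynamics}, Math. Ann. 364 (2016).

\bibitem[Fe1]{Fe1} S. Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. 139 (1994).

\bibitem[Fe2]{Fe2} S. Fenley, \emph{Quasigeodesic Anosov flows and homotopic properties of flow lines}, J. Differential Geom. 41 (1995).

\bibitem[Fe3]{Fe3} S. Fenley, \emph{Non $\RR$-covered Anosov flows in hyperbolic 3-manifolds are quasigeodesic}, arXiv:2210.09238.

\bibitem[Fr]{Fr} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem[Gi]{Gi} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem[GM]{GM} D. Groves, J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

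\bibitem[HW]{HW} F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Hr]{Hr} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem[KM]{KM} J. Kahn, V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KS]{KS} M. Kuga, I. Satake, \emph{Abelian varieties attached to polarized K3-surfaces}, Math. Ann. 169 (1967).

\bibitem[LS]{LS} A. Lubotzky, Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. 347 (2004).

\bibitem[Ma]{Ma} A. Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974).

\bibitem[MS]{MS} E. Mart\'inez-Pedroza, A. Sisto, \emph{Virtual amalgamation of relatively quasiconvex subgroups}, Algebr. Geom. Topol. 12 (2012).

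\bibitem[Os]{Os} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem[PZ]{PZ} N. Paulet, D. Zhang, \emph{An obstruction to fiberwise Anosov flows over 3-dimensional Anosov flows}, arXiv:2601.18487.

\bibitem[PR]{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Si]{Si} C. L. Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen II}, Ann. of Math. 37 (1936).

\bibitem[Th]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[To]{To} P. Tomter, \emph{Anosov flows on infra-homogeneous spaces}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).

\bibitem[Wi]{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, 2021.

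\bibitem[Zh]{Zh} D. Zhang, \emph{Tomter's example revisited}, arXiv:2608.11097.

\end{thebibliography}

\end{document}
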